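\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Prep}{\mathrm{Prep}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Equidistribution of preperiodic points, in families]{Exponential equidistribution of preperiodic points in families of maps on $\bP^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

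\begin{abstract}
DeMarco and Mavraki proved that a subvariety of $S\times\bP^N$ contains a Zariski-dense set of preperiodic points for an algebraic family of endomorphisms if a suitable power of the Green current does not vanish on it. We show that the points with given preperiod and period equidistribute to this current exponentially fast, and we count them with an exponentially small relative error. The family may have arbitrary complex coefficients, and the varieties may have any dimension and any singularities. The main tool is a form of Yamanoi's theorem on moving targets which also describes the nearly extremal case.
\end{abstract}

\maketitle

\section{Introduction}

Fix a smooth irreducible quasiprojective variety $S$ over $\C$ and an integer $d\ge2$. We consider an {\bf algebraic family} $\Phi(s,z)=(s,f_s(z))$ of endomorphisms of $\bP^N$ of degree $d$, parameterized by $S$. Write $\omega$ for the Fubini--Study form of mass one on a projective space. The forms $d^{-n}(\Phi^n)^*\omega$ converge on $S\times\bP^N$ to the {\bf Green current} $\hat T_\Phi$, which has continuous local potentials.

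DeMarco and Mavraki conjectured that a subvariety $\cX\subset S\times\bP^N$, flat over $S$, contains a Zariski-dense set of preperiodic points exactly when
\begin{equation}\label{nonzero}
\hat T_\Phi^{\wedge r}\wedge[\cX]\neq0,
\end{equation}
where $r$ is the least relative dimension of a $\Phi$-special subvariety containing $\cX$ \cite[Conjecture 1.1]{DM}. Their main theorem says that \eqref{nonzero} is sufficient \cite[Theorem 1.5]{DM}. Our aim is {\em to count the preperiodic points forced by \eqref{nonzero} and to determine their distribution, both with an exponentially small error.}

Let $\cY\subset S\times\bP^N$ be a closed irreducible subvariety with $\Phi(\cY)=\cY$. Assume that its fibers over $S$ have dimension $r\ge1$ and that the general fiber is irreducible, of degree $\delta$. Let $\cX\subset\cY$ be a closed irreducible subvariety of dimension $e\ge r$ which dominates $S$. This covers the setting of \cite[Theorem 1.5]{DM}; see \S\ref{density}. For $0\le m<n$ put
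$$\Prep_{m,n}=\{x\in\cX:\Phi^n(x)=\Phi^m(x)\}.$$
The {\bf proper part} $Z_{m,n}$ is the union of the irreducible components of $\Prep_{m,n}$ of codimension $r$ in $\cX$, each taken once. If $e=r$, it is the set of isolated solutions. We measure degrees in a fixed locally closed embedding $S\times\bP^N\subset\bP^{N'}$, with Fubini--Study form $\omega'$, and we put
$$I=\int_{\cX}\hat T_\Phi^{\wedge r}\wedge(\omega')^{e-r}.$$

\begin{theorem}\label{main}
There is a constant $0<\theta<1$ such that the following hold for all $0\le m<n$.
\begin{enumerate}
\item If $\Theta$ is a $C^2$ form of bidegree $(e-r,e-r)$ supported in a compact set $\mathcal K\subset S\times\bP^N$, then
$$\Big|\Big\langle \frac1{d^{nr}}[Z_{m,n}]-\frac1\delta\,\hat T_\Phi^{\wedge r}\wedge[\cX],\ \Theta\Big\rangle\Big|\le C_{\mathcal K}\,\|\Theta\|_{C^2}\,\theta^{\min(m,\,n-m)}.$$
\item We have
$$\deg Z_{m,n}=d^{nr}\big(I/\delta+O(\theta^{\min(m,\,n-m)})\big).$$
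The same formula holds for the union of those components of $Z_{m,n}$ along which the scheme $\Prep_{m,n}$ is generically reduced.
\end{enumerate}
\end{theorem}

Apart from the value of $\theta$, the error term is best possible, in $m$ as well as in $n-m$; see \S\ref{sharp}. The theorem gives a counting form of the conjectured equivalence.

\begin{theorem}\label{iff}
The following are equivalent.
\begin{enumerate}
\item The numbers $d^{-n(r-1)}\deg Z_{m,n}$ are unbounded.
\item $\hat T_\Phi^{\wedge r}\wedge[\cX]\ne0$.
\end{enumerate}
When they hold, every open set meeting the support of this current contains points of $\cX$ of exact preperiod $m$ and exact period $p$, for all sufficiently large $m$ and $p$.
\end{theorem}

We do not prove that Zariski density alone implies (2). Nor does Theorem \ref{main} give a limit when $m$ or $n-m$ stays bounded.

The model for Theorem \ref{main} is the equidistribution theorem of Dujardin and Favre for a marked critical point in a family of maps on $\bP^1$ \cite{DF}; see also Okuyama \cite{Ok}. In higher codimension, Dujardin treated the parameters at which critical orbits hit a fixed target outside a pluripolar set \cite{Du}, and Gauthier and Vigny obtained rates for postcritically finite polynomials \cite{GV}. Torsion values of sections of elliptic schemes are counted in \cite{CDMZ}. For a single map on $\bP^N$, exponential equidistribution of periodic points is due to De Th\'elin, Dinh, and Kaufmann \cite{DDK}. Over $\overline{\mathbb Q}$, when $e=r$ and \eqref{nonzero} holds, Galois orbits of generic sequences of preperiodic points equidistribute by Yuan--Zhang \cite{YZ} and Gauthier \cite{Ga}; those theorems do not count the points. For split maps on $(\bP^1)^k$, a proof of the conjecture itself appears in \cite{DAO}.

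The obstacle to a rate is that $\Prep_{m,n}$ can have, or come extremely close to having, components of excess dimension. Local potential theory does not bound the number of solutions near such a component. We therefore account for almost all solutions at once, including those arbitrarily close to the boundary of $S$. As in Briend--Duval \cite{BD}, most of the ramification of $\Phi^n$ comes from its last few factors. As in Ghioca--Nguyen--Tucker \cite{GNT}, we play this against an $abc$-type inequality with moving targets. The inequality is that of Yamanoi and McQuillan \cite{Y1,Gas}. We need it with polynomial constants and with a remainder term that locates the solutions, so we prove it in that form.

\bigskip\noindent{\bf Contents of this article.}
Section \ref{consequences} derives Theorem \ref{iff} and the theorem of DeMarco and Mavraki, and gives examples. Section \ref{targets} treats moving targets on a Riemann surface and involves no dynamics. Section \ref{degrees} shows that the iterates of $\cX$ do not concentrate near hypersurfaces of low degree. The proof of Theorem \ref{main} is in Section \ref{proof}.

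\section{Some consequences of Theorem \ref{main}}\label{consequences}

\subsection{Zariski density}\label{density}

\begin{proof}[Proof of Theorem \ref{iff}]
If (2) holds, then $I>0$ and Theorem \ref{main} gives (1). If (2) fails, then $\deg Z_{m,n}=O(d^{n(r-1)})$ by Lemma \ref{bezout} below.

For the last assertion let $n=m+p$. If the general point of a component of $Z_{m,n}$ has smaller preperiod or smaller period, then it is also a component of $Z_{m-1,n-1}$ or of some $Z_{m,m+p'}$ with $p'\le p/2$. Apply Theorem \ref{main} to a positive test form supported in the given open set. These components contribute a proportion at most $d^{-r}+o(1)$ of the total.
\end{proof}

The current in \eqref{nonzero} gives no mass to proper subvarieties of $\cX$, so the points in Theorem \ref{iff} are Zariski dense. At the start of \cite[\S6]{DM}, the hypothesis of \cite[Theorem 1.5]{DM} is reduced to the case of an invariant $\cY$, by replacing $\Phi$ with a commuting endomorphism and $\cX,\cY$ with forward images. Our conditions on the fibers then hold after shrinking $S$, a finite base change, and passing to an iterate; the case $r=0$ is trivial. So Theorem \ref{iff} contains that theorem.

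\subsection{$J$-stability}
Take $\cY=S\times\bP^N$ and let $\cX$ run over the components of the critical locus. The family is $J$-stable, in the sense of \cite{BBD}, when $\hat T_\Phi^{\wedge N}\wedge[\cX]=0$ for each $\cX$. Hence $\Phi$ is $J$-stable if and only if $\deg Z_{m,n}=O(d^{n(N-1)})$ for each $\cX$. This is an unconditional counterpart of \cite[Proposition 5.5]{DM}.

\subsection{The shape of the error term}\label{sharp}
Let $S$ be a point, $\cX=\bP^1$ and $f(z)=z^2$. Then $Z_{m,n}$ has $2^n-2^m+2$ points, and the relative error has order $2^{-(n-m)}$ for $m\ge2$.

Next let $f_s(z)=z^2+s$ and $\cX=\C\times\{0\}$. The polynomial $f_s^n(0)-f_s^m(0)$ has degree $2^{n-1}$, and for $m\ge1$ it is divisible by $f_s^{n-m}(0)^2$. So it has at most $2^{n-1}(1-2^{-m})$ distinct roots, and the relative error is at least $2^{-m}$.

\section{Moving targets on a Riemann surface}\label{targets}

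We normalize $dd^c$ so that $dd^c\log|z|=\delta_0$. In this section $C$ denotes absolute constants.

Let $\Gamma$ be a compact Riemann surface, possibly disconnected. A system of {\bf moving targets} $c_1,\dots,c_q$ is the set of roots of a monic polynomial with meromorphic coefficients. Its {\bf height} $\hh$ is the degree of the coefficient map $\Gamma\to\bP^q$. We compute degrees of expressions in the $c_j$ on a cover where the polynomial splits, and divide by the degree of the cover. Thus $\sum\deg c_j=\hh$.

Put $c_0=0$, and let $h$ be meromorphic on $\Gamma$. Assume that no two of $h,c_0,\dots,c_q$ agree identically on a component. A {\bf ratio} is a function $\varrho=(c_l-c_k)/(c_j-c_i)$ with $k\neq l$ and $i\ne j$. Let $E$ be a finite set containing three points of each component, the zeros and poles of all $c_i-c_j$, and the points where a nonconstant ratio equals $1$. The last two conditions require $O(q^4\hh)$ points. Define
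$$\Gamma'=\Gamma\setminus\Big(E\cup\bigcup_{j\ge1}\{h=c_j\}\Big),\qquad \Gamma^*=\Gamma'\setminus h^{-1}\{0,\infty\}.$$
Give $\Gamma^*$ its hyperbolic metric. Norms of $1$-forms and the Laplacian $\Delta$ refer to this metric. Let $dA$ be the area form divided by $2\pi$; its total mass is $\cA=-\chi(\Gamma^*)$.

\subsection{The main inequality}
Set $w(z)=(1+\log^2|z|)^{-1/2}$. For $i\ne j$ in $\{0,\dots,q\}$ put
$$g_{ij}=\frac{h-c_i}{c_j-c_i},\qquad w_{ij}=w(g_{ij}),\qquad \cE=\sum_{i\ne j}w_{ij}^2\,|d\log g_{ij}|^2.$$

\begin{theorem}\label{smt}
For $0<\sigma\le1$,
$$\int_{\Gamma^*}\frac{\sigma}{\sigma+\cE}\,dA\le \cA-q\deg h+C\big(q^2\hh+\sigma\cA+q^8\sigma^{-3}\sqrt{\cA\hh}\big).$$
\end{theorem}

Without its left side, this is a quantitative version of the theorem of Yamanoi and McQuillan. For meromorphic functions on the plane, constants polynomial in $q$ were obtained by Yamanoi \cite{Y2} using holomorphic motions. Our proof follows the negative curvature method of Ahlfors.

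We use two classical facts about a holomorphic function $g$ on the unit disk that omits $0$ and $1$. Landau's inequality says that $w(g)|d\log g|\le C$ in the hyperbolic norm. Schottky's theorem says that $|g|\le C$ on $|z|\le3/4$ if $|g(0)|\le1$. By the first, $w(g)$ is comparable to $w(g(0))$ on $|z|\le 3/4$. By Cauchy's estimates, $w(g)/w(g(0))$ is then bounded in $C^2$ on $|z|\le1/2$. Note also that
\begin{equation}\label{weights}
1/w(ab)\le1/w(a)+1/w(b).
\end{equation}

\begin{proof}
Let $B=\sum_{i\neq j} w_{ij}^2|h-c_i|^{-2}$ and $\kappa=\frac12\Delta\log B$. For pointwise estimates at $p\in\Gamma^*$ we work on the universal covering disk centered at $p$. Let $c_k$ be a target nearest to $h$ at $p$, and put $A_i=(h-c_k)/(h-c_i)$. For $i\ne k$ we have $A_i=g_{ki}/(g_{ki}-1)$, which omits $0$ and $1$, and $|A_i(p)|\le1$.

\smallskip\noindent{\em Step 1. We have $|\kappa|\le C\cE$ and $\int\kappa\,dA\ge q\deg h-Cq^2\hh$.}

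Put $u_{ij}=\log(w_{ij}^2|A_i|^2)$, and let $\pi_{ij}$ be the probability weights proportional to $e^{u_{ij}}$. Then
$$2\kappa=\sum \pi_{ij}\Delta u_{ij}+\sum \pi_{ij}|\nabla u_{ij}|^2-\Big|\sum \pi_{ij}\nabla u_{ij}\Big|^2.$$
Both $|\Delta u_{ij}|$ and $|\nabla\log w_{ij}|^2$ are at most $C\cE$. For $i\ne k$ we have $d\log A_i=(1-A_i)\,d\log g_{ki}$. If $|A_i|\le1/2$, then $\pi_{ij}\le|A_i|^2/w_{ki}^2\le Cw_{ki}^2$. If $|A_i|>1/2$, then $|g_{ki}|\ge1/4$ and $|1-A_i|\le1/|g_{ki}|\le Cw_{ki}$. In both cases $\pi_{ij}|d\log A_i|^2\le C\cE$ at $p$. This proves the first claim.

At each puncture, $\log B-\log\sum_i|h-c_i|^{-2}=O(\log\log(1/|z|))$. So $\int\kappa\,dA$ is the degree of the map $[1/(h-c_i)]_i$ to $\bP^q$, namely $\sum_x\max_i\ord_x(h-c_i)$. Let $e_x=\max_{i\neq j}|\ord_x(c_i-c_j)|$, and let $\mu_x\ge0$ be the order of the pole of $h$ at $x$. Apart from one index realizing the maximum, $\ord_x(h-c_i)\le e_x$. If $\mu_x>e_x$, all these orders equal $-\mu_x$. Hence
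$$\sum_i\ord_x(h-c_i)\le\max_i\ord_x(h-c_i)+q(2e_x-\mu_x).$$
Summing over $x$ and using $\sum e_x\le2q\hh$ gives the second claim.

\smallskip\noindent{\em Step 2. Freezing the targets.}

Let $\eta(p)\le C$ be the supremum of $w(\varrho)|d\log\varrho|$ over all ratios and over $|z|\le1/2$. By the mean value inequality, $\eta(p)^2$ is at most $C$ times the integral of $\sum_\varrho w(\varrho)^2|d\log\varrho|^2$ over $|z|\le3/4$. The metric $w(z)|d\log z|$ has finite area, so Fubini's theorem gives
\begin{equation}\label{eta}
\int\eta^2dA\le C\sum_\varrho\deg\varrho\le Cq^4\hh.
\end{equation}

Choose $l$ maximizing $w_{kl}(p)$. We claim that on $|z|\le1/2$,
\begin{equation}\label{dominant}
w_{ij}|A_i|\le Cw_{kl}.
\end{equation}
There $|A_i|\le C$, and each weight is comparable to its value at $p$. If $|A_i(p)|\le1/2$, then $|A_i|\le Cw(A_i)\le Cw_{ki}\le Cw_{kl}$. Otherwise put $a=|h-c_k|(p)$, so that $a\le|h-c_i|\le2a$ and $|c_i-c_k|\le3a$ at $p$. If $|c_j-c_i|\ge6a$, then $w_{ij}\le Cw_{kj}$. If not, one of $|c_j-c_k|$ and $|c_i-c_k|$ lies between $|c_j-c_i|/2$ and $9a$, and the corresponding weight $w_{kj}$ or $w_{ki}$ is at least $w_{ij}/C$. This proves \eqref{dominant}.

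Write $g_{ij}=\varrho\, g_{kl}+\varrho'$, with $\varrho=(c_l-c_k)/(c_j-c_i)$ and $\varrho'=(c_k-c_i)/(c_j-c_i)$. Then
$$d\log g_{ij}-A_i\,d\log g_{kl}=A_i\,d\log\varrho+(1-A_i)\,d\log\varrho',$$
the last term being absent if $i=k$. We have $\varrho=A_ig_{ij}/g_{kl}$ and $\varrho'=(1-A_i)g_{ij}$. So \eqref{weights} and \eqref{dominant} give $w_{ij}|A_i|\le Cw(\varrho)$ and $w_{ij}|1-A_i|\le Cw(\varrho')$. The holomorphic form on the left is therefore at most $C\eta(p)/w_{ij}(p)$ on $|z|\le1/2$.

Now put
$$\cE_1=\sum w_{ij}^2|A_i\,d\log g_{kl}|^2=B\,|(h-c_k)\,d\log g_{kl}|^2.$$
By Cauchy's estimates, near $p$ the functions $\cE$ and $\cE_1$ have $C^2$ norm at most $Cq^2$, and their difference has $C^2$ norm at most $Cq^2\eta(p)$.

\smallskip\noindent{\em Step 3. Integration.}

Away from the zeros of $\cE_1$ we have $\frac12\Delta\log\cE_1=\kappa-1$. By convexity,
$$\tfrac12\Delta\log(\sigma+\cE_1)\ge\frac{\cE_1}{\sigma+\cE_1}(\kappa-1).$$
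Replace $\cE_1$ by $\cE$ using Step 2, and use $|\kappa|\le C\cE$. At every point we get
$$\tfrac12\Delta\log(\sigma+\cE)\ge\kappa-1+\frac\sigma{\sigma+\cE}-C\sigma-Cq^6\sigma^{-3}\eta.$$
The function $\log(\sigma+\cE)$ and its Laplacian are bounded, so the left side has integral zero. The theorem follows from Step 1 and \eqref{eta}.
\end{proof}

\subsection{The nearly extremal case}\label{extremal}
The rest of the article involves a large parameter $D$, a number $Q>0$, and a number $0<\lambda\le D^{-C_0}$. A quantity is {\bf tiny} if its absolute value is at most $D^{O(1)}\lambda Q$. Only finitely many exponents $O(1)$ will occur, and none depends on $C_0$. We fix $C_0$ last, so that $D^{O(1)}\lambda^{1/2}\le D^{-1}$ for all of them.

We consider functions $u$ on $\Gamma$ which are locally of the form $c\log|z|$ plus a continuous function, and for which $dd^cu$ is a measure. Kato's inequality $dd^c\max(u,0)\ge\mathbf 1_{\{u>0\}}dd^cu$ \cite{BP} gives
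\begin{equation}\label{kato}
(dd^cu)(\{u>0\})\le0.
\end{equation}
The measure
$$\nu_u=dd^c\max(\log|h|,u)+[h=\infty]$$
has total mass $\deg h$ and satisfies $\nu_u\ge-|dd^cu|$.

A {\bf gauge} is a function $1+\max_i\min(\log^+|\phi_i|,a_i)$. Here $a_i\in[0,\infty]$, and the $\phi_i$ are $D^{O(1)}$ meromorphic functions of tiny degree, possibly together with all the $c_j^{\pm1}$, $j\geq1$. When $\hh$ is tiny, the $dd^c$ of a gauge has tiny total variation. We also fix a map $\iota:\Gamma\to\bP^{N'}$ of tiny degree, nonconstant on each component. By adding a tiny number of points to $E$, we always arrange that the nonconstant $\phi_i$, and the nonconstant quotients of coordinates of $\iota$, omit $0,1,\infty$ off $E$.

\begin{prop}\label{islands}
Suppose that $q\le D^{O(1)}$, that $\hh$ and $\deg h-Q$ are tiny, and that
\begin{equation}\label{euler}
-\chi(\Gamma')\le(q-2)Q+O(Q/D).
\end{equation}
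Let $t$ and $\psi$ be gauges with $\psi\ge\max_{j\ge1}|\log|c_j||$, and let $D^3q^6\le K\le D^{O(1)}$. Let $b$ be the number of poles of $h$ in $\Gamma'$ at which $\psi>Kt$, and put $\varepsilon=b+D^{-1/2}Q$.

Then there is a set $\cG$ of $Q-O(\varepsilon)$ simple zeros of $h$, which are centers of disjoint coordinate disks $\{|z|<1\}\subset\Gamma'$, with the following properties.
\begin{enumerate}
\item For $p\in\cG$ we have $\psi+|\log|h/z||\le CKt(p)$ on $|z|\le1/2$.
\item Let $\varphi$ be the pullback by $\iota$ of a function of $C^2$ norm at most $1$, with $t=O(1)$ on the support of $\varphi$. Then the numbers
$$\sum_{p\in\cG}\varphi(p),\qquad\langle[h=\infty],\varphi\rangle,\qquad\langle\nu_0,\varphi\rangle$$
differ from one another by $O(\varepsilon)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $n_0$ and $n_\infty$ be the numbers of distinct zeros and poles of $h$ in $\Gamma'$. Theorem \ref{smt} with $\sigma=D^{-1}q^{-3}$ gives
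\begin{equation}\label{deficit}
\int\frac\sigma{\sigma+\cE}\,dA+(\deg h-n_0)+(\deg h-n_\infty)=O(Q/D).
\end{equation}
So $\Gamma'$ contains $Q-O(Q/D)$ simple zeros, and as many simple poles. They are centers of disjoint standard cusp neighborhoods $0<|z|<1$ in $\Gamma^*$, on which the metric is $|dz|/(|z|(2\pi-\log|z|))$.

A holomorphic function on the unit disk that omits $0$, and equals $1$ only at the center, has a square root omitting $0$ and $1$. So the theorems of Landau and Schottky apply to it. At a simple zero, this shows that the nowhere vanishing functions $b_j=g_{0j}/z$ are bounded by $C$ on $|z|\le3/4$. Call the zero {\em good} if $\max_j|b_j(0)|\ge\exp(-\sigma^{-2})$.

Suppose that a simple zero is not good, and consider the annulus $\sigma^2\le|z|\le\sigma$. Put $\beta_j=-\log|b_j(0)|\ge\sigma^{-2}$. Harnack's inequality gives $|b_j'/b_j|\le C\beta_j$ and $w_{0j}\le C/\beta_j$ there. Hence $w_{0j}|g_{0j}'/g_{0j}|\le C$. The same bound holds for $g_{ij}$ with $i\ne0$, by Landau's inequality on the whole disk. In the hyperbolic norm of $\Gamma^*$ we obtain $\cE\le Cq^2\sigma^2\log^2\sigma\le\sigma$ on the annulus. Its area is at least $1/(C\log(1/\sigma))$. By \eqref{deficit}, only $O(Q\log D/D)$ simple zeros fail to be good. The same argument applies at simple poles, with the functions $1/(zg_{ij})$ in place of the $b_j$.

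For a good zero or pole $p$, let $V_p=\{|z|<1/D\}$. By Landau's inequality, every gauge is comparable on $|z|\le1/2$ to its value at $p$, and $\iota(V_p)$ has diameter $O(1/D)$. Put $u=\psi+K$. By Harnack's inequality, on $|z|\le1/2$ we have $|\log|h/z||\le\psi+C\sigma^{-2}$ at a good zero, and $|\log|hz||\le\psi+C\sigma^{-2}$ at a good pole. So on $\partial V_p$ we have $\log|h|>-u$ in the first case and $\log|h|<u$ in the second. By Stokes' theorem, $\nu_{-u}(V_p)=1$ at good zeros, and $\nu_u(V_p)=1+dd^cu(V_p)$ at good poles. Both measures have total mass $\deg h$ and tiny negative part. Thus each has total variation $O(\varepsilon)$ outside the corresponding disks.

The function $g=\max(\log|h|,-u)-\max(\log|h|,u)$ satisfies $-2u\le g\le0$ and $dd^cg=\nu_{-u}-\nu_u$. Let $v=g+3u-C'Kt$, with $C'$ a large absolute constant. The set $\{v>0\}$ misses the disks of the good poles at which $\psi\le Kt$, so its $\nu_u$-mass is $O(\varepsilon)$. By \eqref{kato}, its $\nu_{-u}$-mass is $O(\varepsilon)$ too. But it contains $\{u>C'Kt\}$. Hence all but $O(\varepsilon)$ good zeros have a point of $V_p$ where $u\le C'Kt$. These form $\cG$, and (1) follows.

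Finally put $K'=C''K$, with $C''$ large. By the same use of Stokes' theorem, $\nu_{-K't}$ gives mass one to each $V_p$ with $p\in\cG$. Up to a tiny total error, $\nu_{K't}$ gives mass one to the disk of each good pole with $\psi\le Kt$. So the integrals of $\varphi$ against these two measures are within $O(\varepsilon)$ of the first two numbers in (2). Each measure differs from $\nu_0$ by $dd^c$ of a function bounded by $K't$, and $K'\int t\,|dd^c\varphi|$ is tiny.
\end{proof}

\section{Degrees and non-concentration}\label{degrees}

From now on, constants may depend on $\Phi$, $\cX$, $\cY$, $\mathcal K$ and the fixed choices below. The exponents $O(1)$ will not depend on $\mathcal K$.

\subsection{Projections and slices}
Choose a very general linear projection $\rho:\bP^N\dashrightarrow\bP^r$. Over a neighborhood of any given point of $S$, its center misses $\cY$. By a partition of unity for a finite affine cover, we may assume that this holds over all of $S$, that $S$ is closed in an affine space with coordinates $s_i$, and that $f_s$ has a homogeneous lift $\hat f_s$ with regular coefficients. The effect on $\deg Z_{m,n}$ is dealt with in Lemma \ref{bezout}. Put
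$$t=1+\max_i\log^+|s_i|,\qquad F_j=\rho\circ\Phi^j:\cX\to\bP^r,\qquad\alpha_j=d^{-j}F_j^*\omega.$$
We write $F=F_n$ and $G=F_m$. For the center of $\rho$ to meet a given secant line is a condition of codimension $r$. So $\{F=G\}\setminus\Prep_{m,n}$ has codimension at least $r$ in $\cX$.

By the Nullstellensatz, $\log\|\hat f_s(v)\|-d\log\|v\|$ and $\log\|\rho(v)\|-\log\|v\|$ are $O(t)$ on the cone over $\cY$. Telescoping gives, with $\alpha_\infty=\hat T_\Phi$,
\begin{equation}\label{potential}
\alpha_n-\alpha_j=dd^cg_{j,n},\qquad|g_{j,n}|\le C_1d^{-j}t\qquad(j\le n\le\infty).
\end{equation}

Let $\Lambda\subset\bP^{N'}$ be a very general linear space of codimension $e-r$, and let $M=\cX\cap\Lambda$. Then $M$ is irreducible of dimension $r$. The set $Z_{m,n}\cap M$ consists of the isolated points of $\Prep_{m,n}\cap M$, and these are also isolated in $\{F=G\}\cap M$. All estimates below are uniform in $\Lambda$.

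Averaging $[\Lambda]$ against a smooth probability measure on the Grassmannian gives a smooth closed positive form $\Omega$. At any point these forms span all $(e-r,e-r)$-forms, as one sees by concentrating the measure near a single $\Lambda$. By compactness, finitely many of them span at every point. So it suffices to prove Theorem \ref{main}(1) for $\Theta=\varphi\,\Omega$, with $\Omega$ fixed, $\varphi\ge0$ compactly supported, and $\|\varphi\|_{C^2}\le1$. Averages over $\Lambda$ refer to the measure defining $\Omega$.

On a projective model of $M$ where the maps under consideration are morphisms, let $L_j=F_j^*\mathcal O(1)$. Let $H$ be the sum of the hyperplane classes coming from $\bP^{N'}$ and from the coordinates $s_i$. All these classes are globally generated. By \eqref{potential},
\begin{equation}\label{classes}
\pm(d^{-n}L_n-d^{-j}L_j)\le Cd^{-j}H,\qquad L_j\le Cd^jH\qquad(j\le n),
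\end{equation}
meaning that the differences are effective classes. Such inequalities can be intersected with nef classes. We set $Q=L_n^r$ and $\lambda=d^{-\min(m,n-m)}$.

\begin{lemma}\label{transfer}
Let $j\le n$, and let $u$ be a function on $M$. Suppose that on general complete intersection curves $\gamma$ of members of $|L_j|$ and $|L_n|$, it is of the type in \S\ref{extremal}, and that $dd^cu$ has total variation at most $A\cdot\gamma$ for a nef class $A$. Then
$$\alpha_n^r(\{u>2C_1d^{-j}t\})\le\alpha_j^r(\{u>0\})+C(A+d^{-j}H)\cdot H^{r-1}.$$
\end{lemma}

\begin{proof}
Let $v=g_{j,n}-C_1d^{-j}t+u$. The set $\{v>0\}$ lies between the two sets in the statement. By Crofton's formula, the form $\sum_i\alpha_n^i\wedge\alpha_j^{r-1-i}$ is an average of multiples of such curves, and its class is at most $CH^{r-1}$. Apply \eqref{kato} to $v$ on each curve. The atoms of $dd^cg_{j,n}$ at infinity have total variation at most $Cd^{-j}H\cdot\gamma$. Averaging gives the result.
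\end{proof}

\begin{lemma}\label{bezout}
We have $Q=d^{nr}I+O(d^{n(r-1)})$. The equation $F=G$ has at most $(L_n+L_m)^r$ isolated solutions on $M$, and
$$(L_n+L_m)^r\le(1+d^{m-n})^rQ+O(d^{n(r-1)}).$$
Shrinking $S$ changes $\deg Z_{m,n}$ by $O(d^{n(r-1)})$.
\end{lemma}

\begin{proof}
By \eqref{classes}, $d^{-nr}Q$ converges with error $O(d^{-n})$. Lemma \ref{transfer} with $u=4C_1d^{-j}(t-T)$ gives
$$\alpha_n^r(\{t>2T\})\le\alpha_j^r(\{t>T\})+O(d^{-j}).$$
Averaging over all slices, we see that the measures $\alpha_n^r\wedge(\omega')^{e-r}$ lose no mass at infinity. So the limit is $I$. The bound on solutions is the refined B\'ezout theorem \cite[\S\S12.2--12.3]{Fu}, and the next inequality follows from \eqref{classes}. Finally, the part of a slice removed by shrinking $S$ has dimension at most $r-1$. On affine charts $\Prep_{m,n}$ has equations of degree $O(d^n)$, so B\'ezout's theorem gives the last claim.
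\end{proof}

This proves Theorem \ref{main} if $I=0$, and also for bounded values of $\min(m,n-m)$. Assume from now on that $I>0$ and that $\min(m,n-m)$ is large. Then $Q$ is comparable to $d^{nr}$. Put
$$l=\lfloor\min(m,n-m)/C_0\rfloor,\qquad D=d^l.$$
An intersection number of $r$ classes among $L_n,L_m,H$ is tiny unless all of them are $L_n$.

\subsection{Non-concentration}
We regard $F$ and $G$ as rational maps to an affine chart $\C^r\subset\bP^r$.

\begin{lemma}\label{nonconc}
Let $P(s,y,y')$ be a nonzero polynomial of degree $D^{O(1)}$ on $S\times\C^r\times\C^r$. Let $\|P(s)\|$ be the largest modulus of its coefficients in $(y,y')$. There is $K=D^{O(1)}$ such that
$$\log^+\|F\|+\log^+\|G\|\le Kt,\qquad|P(s,G,F)|\ge e^{-Kt}\|P(s)\|$$
outside a subset of $M$ of $F^*\omega^r$-measure $O(Q/D)$. In particular, $P(s,G,F)$ does not vanish identically on $M$.
\end{lemma}

\begin{proof}
Let $p_x$ be a form of degree $k$ on $\C^{r+1}$ whose coefficients are sections, not all zero, of a nef class $A$ on a model of $M$. For $y\in\bP^r$, let $|p_x|(y)$ be its modulus at a unit lift of $y$, divided by its maximum on the unit sphere. We claim that for $0<\tau<1$,
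\begin{equation}\label{baseline}
F_j^*\omega^r\big(\{x:|p_x|(F_j(x))<(\tau/C)^k\}\big)\le C(k\tau^2L_j^r+A\cdot L_j^{r-1}).
\end{equation}
By compactness of normalized quasi-plurisubharmonic functions, the maximum of $|p_x|$ is at least $C^{-k}$ on at least half of the lines through any given point. Factor $p_x$ on such a line through $F_j(x)$. If $x$ is in the set in \eqref{baseline}, some root is within distance $\tau/10$ of $F_j(x)$.

Now fix a general line $\ell$. On the curve $F_j^{-1}(\ell)$, the roots $c$ of $p_x|_\ell$ are moving targets of height at most $A\cdot L_j^{r-1}$. In each of two standard charts of $\ell$, use $|dF_j|^2\le2|d(F_j-c)|^2+2|dc|^2$. It shows that the set where $F_j$ is within $\tau/10$ of $c$ has $F_j^*\omega$-area at most $C(\tau^2\deg F_j+\deg c)$. Summing over the roots and averaging over $\ell$ gives \eqref{baseline}.

Suppose next that $p$ has coefficients depending only on $s$, and total degree $D^{O(1)}$. Put $v=\log|p_x|(G(x))$, and fix any constant $a\ge1$. By \eqref{baseline} with $j=m$, there is $K_1=D^{O(1)}$ with
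$$\alpha_m^r(\{v<-K_1t\})=O(D^{-a}).$$
On curves, $dd^cv$ has total variation bounded by the class $D^{O(1)}(L_m+H)$. Apply Lemma \ref{transfer} with $j=m$ and $u=-d^{-m}D^{-a'}(v+K_1t)$, where $a'$ is a large constant. We get
$$\alpha_n^r(\{v<-(K_1+2C_1D^{a'})t\})=O(D^{-a}).$$

Apply this to the homogenization of each nonzero coefficient of $P$ as a polynomial in $y'$, with $D^{a-1}$ larger than the number of coefficients. Then apply \eqref{baseline} with $j=n$ to the homogenization of $P(s,G,\cdot)$, for which $A=D^{O(1)}(L_m+H)$. Together these give the lower bound. The bounds on $F$ and $G$ follow in the same way from the equation of the hyperplane at infinity.
\end{proof}

\section{Forced intersections: the proof of Theorem \ref{main}}\label{proof}

We first describe the solutions of $F=G$ as zeros of a function on a curve, to which Proposition \ref{islands} applies. We then show that a proportion $1/\delta$ of them solve $\Phi^n=\Phi^m$.

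\subsection{The curve and its targets}
Fix a hypersurface of the generic fiber $\mathbf Y$ of $\cY$ which contains the singular locus and the ramification loci of $\rho$ and of $f|_{\mathbf Y}$. Let $V\subset\bP^r$ be the union of its images under $\rho\circ f^j$ for $0\le j\le l$. Then $\rho\circ f^l:\mathbf Y\to\bP^r$ is \'etale over the complement of $V$. Let $P_V(s,\cdot)$ be a reduced homogeneous equation of $V$, of degree $q$. Degrees grow at most exponentially under iteration, so we may take $P_V$ of total degree $D^{O(1)}$.

The set of pairs $(x,o)\in M\times\bP^r$ such that $F(x)\neq G(x)$ and $o$ lies on the line through $F(x)$ and $G(x)$ is irreducible of dimension $r+1$. It dominates $\bP^r$. Let $\Gamma$ be the smooth compact model of its fiber over a very general point $o$, with its map $\iota$ to $\bP^{N'}$. No component of $\Gamma$ lies in a prescribed proper subvariety of the set of pairs.

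The curve $\Gamma$ is a union of generically transverse components of the zero scheme of $r-1$ sections $e_1,\dots,e_{r-1}$ of $L_n+L_m$. These sections express that $F$ and $G$ have the same projection from $o$. By the refined B\'ezout theorem, $L_m\cdot\Gamma$ and $H\cdot\Gamma$ are tiny, and $L_n\cdot\Gamma$ exceeds $Q$ by at most a tiny amount. More precisely, $H\cdot\Gamma=O(d^{n(r-1)})$.

With $\hat G=(1,G)$ and $\hat o=(1,o)$, define $h$ on $\Gamma$ by
$$F=[\hat G+h\hat o].$$
Then $\deg h\le(L_n+L_m)\cdot\Gamma$, and the $Q$ points of $F^{-1}(o)$ are poles of $h$. So $\deg h-Q$ is tiny. Let $c_1,\dots,c_q$ be the roots of $P_V(s,\hat G+c\,\hat o)$; their height is tiny. Apply Lemma \ref{nonconc} to $P_V(s,\hat G)$, to $P_V(s,\hat F)$, and to the discriminant of $P_V$ on the line through $F$ and $G$. It shows that $h,0,c_1,\dots,c_q$ are distinct on each component.

\begin{lemma}\label{ramification}
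The set $E$ can be chosen so that \eqref{euler} holds, and so that the simple zeros of $h$ in $\Gamma'$ map injectively to transverse solutions of $F=G$ in the smooth locus of $M$.
\end{lemma}

\begin{proof}
Fix a smooth affine open set $\cX^\circ\subset\cX$ with \'etale coordinates. Let $t^\circ=1+\log^+\|x\|$ for a closed affine embedding of $\cX^\circ$. Let $E_0\subset\Gamma$ consist of the points required in Section \ref{targets}, the points outside $\cX^\circ$, and those where $G$ is infinite, $G=o$, or $P_V(s,\hat o)=0$. Its cardinality is tiny.

\smallskip\noindent{\em The targets are hit at few points.}
Let $J$ be the Jacobian of $\rho\circ\hat f^l$ with respect to $\rho$, on the cone over the normalization of $\mathbf Y$. Along a prime divisor over $V$ with ramification index $k$, the function $P_V\circ\rho\circ\hat f^l$ vanishes to order $k$ and the ramification divisor has multiplicity $k-1$. So the quotient $(P_V\circ\rho\circ\hat f^l)/J$ is a regular section of $\mathcal O((q-r-1)D+r+1)$. Its divisor is the reduced preimage of $V$ plus the ramification divisor of $\rho$.

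As a rational expression, this quotient has total degree $D^{O(1)}$. After multiplication by a polynomial in $s$ of degree $D^{O(1)}$, it is regular over $S$, with poles of order $D^{O(1)}$ at infinity. Pull it back to $\Gamma$ by $\Phi^{n-l}$. The result is nonzero on each component and vanishes wherever $h=c_j$ off $E_0$, for $j\geq1$. Since $DL_{n-l}\le L_n+CDH$, the number of these points is at most
\begin{equation}\label{fewhits}
(q-r-1)Q+O(Q/D).
\end{equation}

\smallskip\noindent{\em The genus is small.}
The sections $e_i$ and the equations of $\Lambda$ are $e-1$ equations on $\cX^\circ$. The maximal minors of their Jacobian matrix define a vector field $\xi$ along the curve, twisted by $(r-1)(L_n+L_m)$ and by $\iota^*\mathcal O(e-r)$. It is nonzero on each component. Locally on $\cX^\circ$, it is the restriction of an ambient vector field whose flow preserves the curve. So it lifts holomorphically to the normalization $\Gamma$.

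By the chain rule, the derivatives of $F$ and $G$, measured in the Fubini--Study metric, are at most $e^{Cnt^\circ}$. So $\xi$, applied to a general linear coordinate of $\cX^\circ$, has norm $O(e^{Cnt^\circ})$. This coordinate has a pole at every point of $\Gamma$ outside $\cX^\circ$. Hence the poles of $\xi$ have total order $O(nH\cdot\Gamma)$, which is tiny because $\lambda\ge d^{-n/2}$. Taking the degree of $\xi$, we find
\begin{equation}\label{genus}
-\chi(\Gamma)+\#\{\xi=0\}\le(r-1)Q+O(Q/D).
\end{equation}

Put $E=E_0\cup\{\xi=0\}$. The sum of \eqref{fewhits} and \eqref{genus} gives \eqref{euler}. Off $E$, the $e-1$ equations have independent differentials. At a simple zero of $h$, the equation $h=0$ is transverse to them. This proves the second assertion.
\end{proof}

\subsection{Separating the sheets of $\rho$}\label{sheets}
This subsection is not needed if $\delta=1$, for instance if $\cY=S\times\bP^N$. Otherwise we use auxiliary functions, as in the classical comparison of heights on a curve.

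On the cone over $\cY$, a general linear form $y$ satisfies an equation $\mathcal F(s,\rho,y)=0$. It is homogeneous of degree $\delta$, monic in $y$, and absolutely irreducible over $\C(S)$. Let $\cC$ be the variety of points $(s,G,o,h,y_1,y)$ with
$$\mathcal F(s,\hat G,y_1)=0=\mathcal F(s,\hat G+h\hat o,y).$$
It is finite and flat of degree $\delta^2$ over $S\times\C^{2r+1}$. It is irreducible, being birational to the fiber product of $\cY$ with its cone. The maps $\Phi^m$ and $\Phi^n$ supply $y_1$ and $y$, and so define a meromorphic map $\Gamma\to\cC$.

Away from the discriminant of $\mathcal F(s,\hat G,\cdot)$, the divisor $\{h=0\}\subset\cC$ is the disjoint union of $W_1=\{y=y_1\}$ and $W_2=\{y\neq y_1\}$. These have $\delta_1=1$ and $\delta_2=\delta-1$ sheets over the variables $(s,G,o,y_1)$. We add the zeros of this discriminant to $E$. A zero of $h$ in $\Gamma'$ then lies in $\Prep_{m,n}$ exactly when it maps to $W_1$.

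Put $k_i=\lfloor(\delta D-\delta^2)/\delta_i\rfloor$. Let $t_1$ be one plus the largest $\log^+$ of a coordinate of $(s,G,o)$.

\begin{lemma}\label{auxiliary}
For $i=1,2$ there is a regular function $R_i$ on $\cC$ with these properties.
\begin{enumerate}
\item It vanishes to order at least $k_i$ along $W_i$.
\item We have $\log|R_i|\le D\log^+|h|+K_2t_1$, with $K_2=D^{O(1)}$.
\item Its norm $\cN_i$ to $S\times\C^{2r+1}$ is a polynomial of degree $D^{O(1)}$. Some coefficient $P_i(s,G,o)$ of $\cN_i$, as a polynomial in $h$, has maximum modulus at least $\exp(-D^{O(1)})$ on a fixed ball.
\end{enumerate}
\end{lemma}

\begin{proof}
We look for $R_i=\sum R_{ab}(s,G,o,y_1)h^ay^b$ with $a+b\le D$ and $b<\delta$. There are more than $\delta D-\delta^2$ unknowns. Condition (1) imposes $\delta_ik_i$ linear equations on them, whose coefficients have degree $O(D)$, by implicit differentiation. Cramer's rule gives a nonzero polynomial solution of degree $D^{O(1)}$, and of degree less than $\delta$ in $y_1$.

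Scale it so that the coefficients of the monomials in $h,y,y_1$ have maximum modulus one on a fixed ball of $S\times\C^{2r}$ away from the discriminant. The Bernstein--Walsh inequality on an affine variety \cite{Sa} bounds such a polynomial of degree $k$ by $e^{Ckt_1}$. This gives (2).

Inverting the Vandermonde matrices in $y$ and $y_1$, and using Cauchy's estimates in $h$, we see that $|R_i|\ge e^{-CD}$ somewhere on a fixed compact subset of $\cC$. So the functions $D^{-O(1)}\log|R_i|$ form a relatively compact family of plurisubharmonic functions on a resolution of $\cC$, which is connected. Hence the mean of $\log|\cN_i|$ on a fixed ball is at least $-D^{O(1)}$. This gives (3).
\end{proof}

We add to $E$ the zeros of those coefficients of $\cN_1$ and $\cN_2$ that do not vanish identically. These points are tiny in number.

\subsection{Locating the solutions of $F=G$}
Let $T$ be a large constant multiple of the maximum of $t$ on the support of $\varphi$. We apply Proposition \ref{islands} with the gauge
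$$\psi=\max\Big\{t_1,\ 1+\max_{j\ge1}|\log|c_j||,\ 1+\max_{i=1,2}\min\big(\log^+(1/|P_i|),\,TK\big)\Big\}.$$
The last entry is omitted if $\delta=1$. We claim that for a suitable $K=D^{O(1)}$, the average of the number $b$ over $(\Lambda,o)$ is $O(Q/D)$.

Up to a tiny number, the poles of $h$ are the points of $F^{-1}(o)$. Their counting measures average over $o$ to $F^*\omega^r$. Lemma \ref{nonconc} bounds $t_1$ at these points, outside a set of measure $O(Q/D)$. It also bounds from below the two extreme coefficients $P_V(s,\hat G)$ and $P_V(s,\hat o)$ of the polynomial defining the $c_j$, relative to the others. So it bounds $|\log|c_j||$.

The last entry of $\psi$ can exceed $Kt$ only on the compact set $\{t\le T+1\}$. By Lemma \ref{auxiliary}, the plurisubharmonic function $\log\|P_i(s)\|$ has local $L^1$ norms $D^{O(1)}$ on a resolution of $\cX$. The Chern--Levine--Nirenberg inequality \cite[Chapter III, \S3]{De} and \eqref{potential} give
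$$\int_{\{t\le T+1\}}\big|\log\|P_i(s)\|\big|\ \alpha_n^r\wedge\Omega\le D^{O(1)}.$$
Markov's inequality and Lemma \ref{nonconc}, applied to $P_i$, now prove the claim.

We obtain a set $\cG$ of $Q-O(\varepsilon)$ transverse solutions of $F=G$, where $\varepsilon$ has average $O(D^{-1/2}Q)$. Write $\cG=\cG_1\sqcup\cG_2$, with $\cG_1=\cG\cap\Prep_{m,n}$. By Lemma \ref{bezout}, $\cG$ contains all but $O(\varepsilon)$ of the isolated solutions of $F=G$. Therefore
\begin{equation}\label{almostall}
\cG_1\subset Z_{m,n}\cap M,\qquad\#\big((Z_{m,n}\cap M)\setminus\cG_1\big)=O(\varepsilon).
\end{equation}

\begin{lemma}\label{split}
We have $\#\cG_1=Q/\delta+O(\varepsilon)$ and $\sum_{\cG_1}\varphi=\delta^{-1}\sum_{\cG}\varphi+O(\varepsilon)$.
\end{lemma}

\begin{proof}
We may assume $\delta>1$. Since $\delta_1+\delta_2=\delta$, Proposition \ref{islands} reduces the lemma to the upper bounds
\begin{equation}\label{upper}
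\#\cG_i\le\frac{\delta_i}\delta Q+O(\varepsilon),\qquad\sum_{\cG_i}\varphi\le\frac{\delta_i}\delta\langle\nu_0,\varphi\rangle+O(\varepsilon)\qquad(i=1,2).
\end{equation}
Note that $D/k_i=\delta_i/\delta+O(1/D)$. The degree of $R_i$ on $\Gamma$ is at most $D\deg h$ plus a tiny amount. Counting its zeros gives the first bound.

For the second, let $p\in\cG_i$ be in the support of $\varphi$. We show that
\begin{equation}\label{circle}
|R_i|\ge\exp(-D^{O(1)})\quad\text{on some circle $|z|=e^{-\tau}\le1/D$ about $p$.}
\end{equation}
By Proposition \ref{islands}(1) and the choice of $T$, we have $\psi<TK$ on $|z|\le1/2$. So on this disk $\cN_i=\sum_{j=0}^Jz^jb_j(z)$, where $1\le J\le D^{O(1)}$ and each $b_j$ is either zero or nowhere zero. Moreover $|b_j|\le e^{a}$ for all $j$, and $|b_j(0)|\ge e^{-a}$ for some $j$, where $10J^3+D\le a\le D^{O(1)}$.

Put $\beta_j=a-\log|b_j(0)|$. On $|z|=e^{-\tau}$, Harnack's inequality gives
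$$\log|z^jb_j|=a-j\tau-\beta_j(1+O(e^{-\tau})).$$
Choose $\tau\in[a,2a]$ so that the finite numbers $j\tau+\beta_j$ differ pairwise by at least $\log4J$. This is possible because the excluded values of $\tau$ have total length less than $a$. The least of these numbers is at most $2a(J+1)$. The corresponding term of $\cN_i$ is then at least twice the sum of the others, on the whole circle. Since the conjugates of $R_i$ are bounded above by Lemma \ref{auxiliary}(2), we get \eqref{circle}.

Now set $U_0=D\log^+|h|+K_2t_1$ and $U=\max(\log|R_i|,\,U_0-K_3)$. Here $K_3=D^{O(1)}$ is so large that $U=\log|R_i|$ near all the circles \eqref{circle}. The measure $dd^cU+D[h=\infty]$ has tiny negative part, and it gives mass at least $k_i$ to the disk bounded by each circle. As $|U-U_0|\le K_3$, its pairing with $\varphi$ differs from $D\langle\nu_0,\varphi\rangle$ by a tiny amount. The function $\varphi$ is nonnegative and varies by $O(1/D)$ on each disk. Dividing by $k_i$ gives the second bound in \eqref{upper}.
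\end{proof}

\subsection{Conclusion}
Put $\theta=d^{-1/(2C_0)}$, so that $D^{-1/2}=O(\theta^{\min(m,n-m)})$.

Choose $(\Lambda,o)$ with $\varepsilon=O(D^{-1/2}Q)$. By \eqref{almostall} and Lemmas \ref{split} and \ref{bezout},
$$\deg Z_{m,n}=d^{nr}\big(I/\delta+O(D^{-1/2})\big).$$
The points of $\cG_1$ are transverse solutions, so $\Prep_{m,n}$ is generically reduced along the components through them. This proves part (2).

By \eqref{almostall}, Lemma \ref{split} and Proposition \ref{islands}(2), for very general $(\Lambda,o)$ we have
$$\sum_{x\in Z_{m,n}\cap M}\varphi(x)=\frac1\delta\sum_{x\in F^{-1}(o)\cap M}\varphi(x)+O(\varepsilon).$$
Averaging over $\Lambda$ and $o$ gives
$$\frac1{d^{nr}}\langle[Z_{m,n}],\varphi\,\Omega\rangle=\frac1\delta\int_\cX\varphi\,\alpha_n^r\wedge\Omega+O(D^{-1/2}).$$
By \eqref{potential} and integration by parts, replacing $\alpha_n$ by $\hat T_\Phi$ changes the integral by $O(d^{-n})$. This proves part (1), and Theorem \ref{main}. \qed

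\end{document}
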